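\documentclass[a4paper,12pt]{article}
\usepackage{enumerate, theorem}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[height=22.5cm, width=15cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\parag}[1]{\paragraph{\textsc{#1.}}}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{On nearly smooth complex spaces\\ and positivity of the tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parag{Abstract} We prove that a point of a normal complex space is a quotient singularity if and only if the regular part of some neighbourhood carries a semipositively curved Finsler metric of finite volume, for which holomorphic discs shrinking to the point cannot keep their speed bounded below. The metric may be singular and need not be K\"ahler, or even Hermitian. Mori's theorem on ample tangent bundles and the recent theorem of Xu and Liu that nearly smooth spaces have quotient singularities are two special cases.\\
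We also give a sharp lower bound for the dimension of the fibres of a split morphism from a smooth affine variety over the locus where the target fails to have quotient singularities.

\parag{AMS classification} 32 C 20 - 32 S 05 - 32 Q 10 - 14 B 05 - 14 E 30.

\parag{Key words} Quotient Singularity - Nearly Smooth Space - Finsler Metric - Symmetric Tensor - Liouville Form - Direct Factor.

\tableofcontents

\section*{Introduction}

Barlet and Magn\'usson [B-M] call a normal complex space {\em nearly smooth} when it is locally a finite image of a manifold, and they build fundamental classes and a geometric intersection theory on such spaces. Quotient singularities are nearly smooth. The converse was conjectured by Gurjar [G.03] and Koll\'ar [K.07], and has just been established by Xu [X.26] and Liu [L.26], in both cases through positive characteristic. Their theorem recognizes a quotient singularity from a smooth cover, which has to be given in advance. Our purpose is to recognize it from the geometry of the regular part alone.

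The main result (theorem \ref{main}) is the following alternative. Suppose that the regular part of a normal space carries a possibly singular Finsler metric with semipositive curvature and finite volume. Then {\em each point is a quotient singularity, or else all its neighbourhoods contain holomorphic discs of a fixed size for this metric}. Nothing is assumed on the singularity besides normality, and the criterion so obtained is necessary and sufficient.

This is a local counterpart of the conjectures of Frankel and Hartshorne, proved in [S-Y.80] and [Mo.79]. Applied to the vertex of a cone it gives Mori's theorem over $\C$. Applied to the direct image of the Euclidean metric by a finite map it gives the theorem of Xu and Liu, which we do not use. Among earlier local results on curvature bounded below, we mention that non-collapsed limits of K\"ahler manifolds with a lower bound on the bisectional curvature are normal complex spaces [GL.18], and in fact manifolds [L-T.21]. These results concern K\"ahler metrics which can be approximated by smooth ones.

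The proof takes place on the cotangent bundle of the regular part. Finiteness of the volume allows us, thanks to the finite generation of log canonical rings, to complete this bundle over the singular set by a subset of codimension at least two. The condition on discs forces the new fibre to be Lagrangian, and from such a fibre we construct the smooth cover. The completion has symplectic singularities in the sense of [Be.00]. For affine closures of cotangent bundles, the link between this property and the birational geometry of the projectivized bundle appears in the work of Fu and Liu [F-L.25].

In the last section we return to images of manifolds. The stability theorem of [B-M], and its sharpening in [L.26], apply to equidimensional maps. For the morphisms considered by Boutot [Bo.87], where the functions on the target form a direct factor, we prove that the fibres have to be large over the non-quotient singularities. In relative dimension $r$, the general fibre over a component of codimension $c$ of the non-quotient locus has dimension at least $(r+c)/2$, and this bound is attained (theorem \ref{split}).

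\section{Semipositive metrics on a normal complex space}

Throughout, $M$ is a connected normal complex space of dimension $n\geq1$, $U$ is its regular part and $\D$ is the unit disc. Smooth points count as quotient singularities.

\subsection{Definition and first properties.}

Let $\pi : T^*U\to U$ be the cotangent bundle. In canonical coordinates $(z,p)$ its Liouville form is $\lambda=\sum p_j\,dz_j$ and its symplectic form is $\sigma=d\lambda$. The Lebesgue measure of these coordinates is a constant multiple of $|\sigma^n\wedge\bar\sigma^n|$, so it is globally defined. We call it the Liouville measure.

As in [Kb.75], we describe a Finsler metric through its dual.

\begin{defn}\label{metric}
A {\bf\em semipositive metric} on $U$ is a function $\Psi:T^*U\to[0,+\infty[$ such that $\Psi(tp)=|t|\,\Psi(p)$ for all $t\in\C$ and such that $\log\Psi$ is plurisubharmonic. The {\bf\em length} of a vector $v\in T_mU$ is
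$$
\|v\| := \sup\{\,|p(v)| \ : \ p\in T^*_mU,\ \Psi(p)\leq1\,\}\ \in[0,+\infty].
$$
The {\bf\em volume} of the metric is the Liouville measure of $\{\Psi<1\}$. Its {\bf\em Bloch radius} at a point $x$ of $M$ is
$$
\beta(x):=\inf_{M'}\ \sup_{g}\ \inf_{u\in\D}\|g'(u)\|,
$$
where $M'$ runs over the neighbourhoods of $x$ and $g$ over the holomorphic maps $\D\to M'\cap U$.
\end{defn}

For a smooth Hermitian metric, with dual norm $\Psi$, the first condition means that the tangent bundle is semipositive in the sense of Griffiths, and the volume is the usual one up to a constant. In general we ask $\Psi$ to be neither continuous, nor convex on the fibres, nor positive outside the zero section.

\begin{thm}\label{main}
For a point $x$ of a normal complex space $M$ the following conditions are equivalent.
\begin{enumerate}[i)]
\item The point $x$ is a quotient singularity.
\item There is a finite surjective map of germs $(\C^n,0)\to(M,x)$.
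\item The regular part of some neighbourhood of $x$ carries a semipositive metric of finite volume such that $\beta(x)=0$.
\end{enumerate}
\end{thm}

\parag{Remarks}
\begin{enumerate}[i)]
\item A lower bound on the curvature is enough. If $\log\Psi+\chi\circ\pi$ is plurisubharmonic for a bounded function $\chi$, we replace $\Psi$ by $e^{\chi\circ\pi}\Psi$. This affects neither the finiteness of the volume nor the vanishing of $\beta(x)$.
\item Some curvature hypothesis is needed, since the metric induced by a local embedding in $\C^N$ always satisfies the two other conditions. The condition $\beta(x)=0$ is needed too (see the example ending section 4).
\end{enumerate}

Obviously i) implies ii), and the next lemma shows that ii) implies iii). The remaining implication is proved in paragraph \ref{proofmain}.

\begin{lemma}\label{model}
Let $q:Y\to M$ be a proper, finite and surjective holomorphic map, where $Y$ is a bounded domain in $\C^n$ and $q^{-1}(x)=\{0\}$. Then
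$$
\Psi(p):=\max_{y\in q^{-1}(\pi(p))}|p\circ d_yq|
$$
is a semipositive metric of finite volume on $U$, and $\beta(x)=0$.
\end{lemma}

\parag{Proof} As $q$ is open and finite, $\Psi$ is continuous. Outside the branch locus $\log\Psi$ is locally a maximum of finitely many plurisubharmonic functions, so it is plurisubharmonic everywhere. Outside the branch locus again, $T^*Y\to T^*U$ is a covering which locally preserves the Liouville measure. The preimage of $\{\Psi<1\}$ lies in the product of $Y$ by the unit ball, so the volume is finite.

Given $\varepsilon>0$, choose $M'$ with $q^{-1}(M')\subset\{|y|<\varepsilon\}$, and let $g:\D\to M'\cap U$ satisfy $\|g'\|\geq b$. An irreducible component of $\D\times_MY$ which maps onto $\D$ defines a multivalued lifting of $g$. Outside a discrete set it has local branches $g_1,\dots,g_e$, and $\|g'\|\leq|g_j'|$ by the definition of $\Psi$. Hence the continuous function
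$$
u\mapsto\frac1e\sum_j|g_j(u)|^2-b^2|u|^2
$$
is subharmonic. It is non-negative at the origin, and the maximum principle gives $b\leq\varepsilon$.\fin

Here is another way to check the hypotheses of iii).

\begin{lemma}\label{dominated}
Let $\phi$ be a continuous function on $M$, of class $C^2$ on $U$, with Levi form $\mathcal L_\phi$. If a semipositive metric satisfies $\|v\|^2\leq\mathcal L_\phi(v)$ for all $v\in TU$, then it has finite volume near each point $x$ of $M$, and $\beta(x)=0$.
\end{lemma}

\parag{Proof} Each fibre of $\{\Psi<1\}$ lies in the ellipsoid $\{p : |p(v)|^2\leq\mathcal L_\phi(v)\ \forall v\}$. So the volume is bounded by a constant times $\int(i\partial\bar\partial\phi)^n$. On a resolution of $M$ the function $\phi$ is continuous and plurisubharmonic, so this integral is locally finite by the Chern--Levine--Nirenberg inequality. If $g:\D\to M'\cap U$ satisfies $\|g'\|\geq b$, then $\phi\circ g-b^2|u|^2$ is subharmonic, and $b^2$ is at most the oscillation of $\phi$ on $M'$.\fin

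\subsection{Results used in the sequel}

Besides resolution of singularities we shall use the following known theorems. For a plurisubharmonic function $\varphi\not\equiv-\infty$ on a manifold, $\mathcal J(\varphi)$ is the coherent ideal of germs $h$ such that $|h|^2e^{-2\varphi}$ is integrable. For a coherent ideal $\mathfrak a$ we write $|\mathfrak a|$ for the maximum of the moduli of a system of local generators.

\begin{enumerate}[(A)]
\item On a normal space, a plurisubharmonic function defined outside an analytic subset of codimension at least $2$ is bounded above near each point of this subset [G-R.56].
\item We have $\mathcal J(\varphi)=\bigcup_{\varepsilon>0}\mathcal J((1+\varepsilon)\varphi)$ [G-Z.15].
\item Locally $e^{\varphi}\leq C\,|\mathcal J(\varphi)|$. This is Demailly's consequence of the Ohsawa--Takegoshi theorem ([D.92], proposition 3.1; see also [D.12]).
\item On a weakly pseudoconvex K\"ahler manifold, let $L$ be a line bundle with a singular metric, with local weights $\varphi$, whose curvature dominates a K\"ahler form. Then $H^i(K\otimes L\otimes\mathcal J(\varphi))=0$ for $i\geq1$ (Nadel's theorem, see [D.12]).
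\item Let $\rho:X\to M$ be a projective surjective map from a manifold and let $\Delta$ be an effective $\Q$-divisor with simple normal crossings and coefficients $<1$. Assume that $K_X+\Delta$ is $\rho$-big. Then $\bigoplus_{k\geq0}\rho_*\mathcal O(\lfloor k(K_X+\Delta)\rfloor)$ is a locally finitely generated $\mathcal O_M$-algebra. See [BCHM] for algebraic varieties, and [Fj.22] or [DHP] for complex spaces.
\item If, locally on a normal space, all holomorphic forms of top degree on the regular part extend to a resolution, then so do the holomorphic forms of every degree ([K-S.21], theorem 1.4).
\end{enumerate}

\section{Cotangent hulls}

\subsection{Definition and first properties.}

\parag{Notation and terminology} A {\bf tensor of degree $k$} on $M$ is a holomorphic function on $T^*U$ which is homogeneous of degree $k$ on the fibres. The tensors of degree $k$ are the sections of a coherent sheaf $\mathcal P_k$ on $M$, namely the direct image of $\Sym^kT_U$. In particular $\mathcal P_0=\mathcal O_M$, and $\mathcal P_1$ is the tangent sheaf.

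Let $H=(H_1,\dots,H_l)$ be a system of tensors of degrees $k_i\geq1$ which contains generators of $\mathcal P_1$. Then $(\pi,H)$ embeds $T^*U$ as a closed submanifold of $U\times\C^l$. Its closure in $M\times\C^l$ is analytic.\footnote{With the notation of the proof of theorem \ref{existence}, apply Remmert's theorem to the graph of the meromorphic map defined by $H$ on the projective completion of $\mathcal T^*$.} We denote by $Z_H$ the normalization of this closure, by $\pi:Z_H\to M$ the projection and by $Z_{H,x}$ the fibre over $x$. We have $\pi^{-1}(U)=T^*U$, and the action of $\C^*$ on covectors extends to $Z_H$.

\begin{defn}\label{hull}
Assume that $M$ is Stein. A space $Z=Z_H$ as above is called a {\bf\em cotangent hull} of $M$ if
\begin{enumerate}[i)]
\item the set $Z\setminus T^*U$ has codimension at least $2$ in $Z$;
\item the form $\lambda$ extends holomorphically to a resolution of $Z$ (and so to all of them).
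\end{enumerate}
\end{defn}

A hull is a normal Stein space of dimension $2n$, and it restricts to a hull over each connected Stein open subset of $M$. Each fibre $Z_x$ has dimension at least $n$, and $H$ maps it finitely onto a weighted cone in $\C^l$. The dimension of such a cone is its dimension at the origin, so $x\mapsto\dim Z_x$ is upper semicontinuous.

\begin{lemma}\label{easy}
Let $Z$ be a cotangent hull of $M$. If $x$ is a quotient singularity, then $\dim Z_x=n$.
\end{lemma}

\parag{Proof} We may assume that $M=B/G$, where $B$ is a ball and $G$ is a finite unitary group without pseudo-reflections. The normal Stein spaces $Z$ and $T^*B/G$ both contain $T^*U$ with a complement of codimension at least $2$. They have the same algebra of holomorphic functions, so they are isomorphic over $M$.\fin

The next lemma is a variant of the equidimensionality of Lagrangian fibrations (compare [Ma.00] and [Kl.06]).

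\begin{lemma}\label{isotropic}
Let $Z$ be a cotangent hull, $\tilde Z\to Z$ a resolution, $D$ a prime divisor in $\tilde Z$ and $F$ its image in $Z$. If the pull-back of $\lambda$ to the regular part of $D$ is zero, then $\dim F\leq n$.
\end{lemma}

\parag{Proof} Put $m:=\dim F$ and choose holomorphic functions $h_1,\dots,h_m$ on $Z$ whose differentials are generically independent on $F$. Their Poisson brackets $\{h_i,h_j\}$ are holomorphic on $T^*U$, hence on $Z$ by condition i) of definition \ref{hull}.

At a general point of $D$, complete the $h_i$ to local coordinates
$$
(h_1,\dots,h_m,y_{m+1},\dots,y_{2n-1},s)\qquad\text{with}\quad D=\{s=0\}.
$$
The form $\sigma$ is holomorphic and its pull-back to $D$ vanishes. So in the coframe $(dh,dy,ds/s)$ its matrix is $sA$, with $A$ holomorphic. For $s\neq0$ let $\Pi$ be the inverse matrix, and cut $A$ and $\Pi$ into blocks according to $2n=m+(2n-m)$. Up to sign the entries of $\Pi_{11}$ are the $\{h_i,h_j\}$, so they are bounded. In the identity
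$$
I_m-sA_{11}\Pi_{11}=sA_{12}\Pi_{21}
$$
the left-hand side is therefore invertible for small $s\neq0$, and the right-hand side has rank at most $2n-m$. Hence $m\leq n$.\fin

\subsection{Existence of the hull}

\begin{thm}\label{existence}
If $U$ carries a semipositive metric $\Psi$ of finite volume, then each point $x$ of $M$ has a Stein neighbourhood which admits a cotangent hull.
\end{thm}

\parag{Proof} We shrink $M$ around $x$ whenever needed, keeping it connected, Stein and embedded in an open subset of $\C^N$.

\smallskip
-- {\em The projective bundle.} Let $\nu:\tilde M\to M$ be a projective resolution which is an isomorphism over $U$ and dominates the Nash modification. Then $T_U$ extends to a subbundle $\mathcal T$ of $\tilde M\times\C^N$. The determinant $J$ of $d\nu:T_{\tilde M}\to\mathcal T$ defines an effective divisor lying over $\Sing M$. Let $\rho:\PP\to M$ be the manifold of lines in $\mathcal T^*$, put $L:=\mathcal O_\PP(1)$, and let $\Gamma$ be the divisor of $J$ on $\PP$. Then
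\begin{equation}\label{canonical}
K_\PP\sim\Gamma-nL\qquad\text{and}\qquad\rho_*L^k=\mathcal P_k\quad(k\geq0).
\end{equation}
For the second equality, note that a section of $\Sym^kT_U$ is a holomorphic map to $\Sym^k\C^N$. It extends across $\Sing M$ by normality, and on $\tilde M$ it takes its values in $\Sym^k\mathcal T$ by continuity.

The function $(m,w)\mapsto\log\Psi\big(\sum w_jdz_j|_{T_mU}\big)$ is plurisubharmonic on $U\times\C^N$. By (A) it is locally bounded above on $M\times\C^N$. Since $\mathcal T^*$ is a quotient of $\tilde M\times\C^N$, the function $\log\Psi$ extends plurisubharmonically to $\mathcal T^*$. It defines a singular metric on $L$ with plurisubharmonic weights $\varphi=\log\Psi(\epsilon)$, where $\epsilon$ is a local frame of $L^{-1}$.

On $\mathcal T^*$ the form $\sigma^n$ is the product of $J$ by a local holomorphic volume form. Integrating along the lines, we see that the volume of $\Psi$ is computed locally on $\PP$ by the integral of $|J|^2e^{-2n\varphi}$, up to a constant. So $J\in\mathcal J(n\varphi)$. By (B) and the compactness of $\rho^{-1}(x)$, we may assume that $J\in\mathcal J(a\varphi)$ for some $a>n$. Fix a rational number $c$ with $n<c<a$.

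\smallskip
-- {\em From the metric to tensors.} Let $\mathfrak b_j$ be the base ideal of the global sections of $L^j$. It is trivial over $U$, by (\ref{canonical}) and Cartan's theorem A. We claim that for some $j$
\begin{equation}\label{integrable}
|J|^2\,|\mathfrak b_j|^{-2c/j}\quad\text{is locally integrable near }\rho^{-1}(x).
\end{equation}
Let $A$ be a $\rho$-very ample line bundle, endowed with a smooth metric of positive curvature, and put $E:=K_\PP\otimes A^{2n}$. Applying (D) over the Stein open subsets of $M$ we get, for all $k\geq1$,
$$
R^i\rho_*\big(E\otimes A^{-i}\otimes L^k\otimes\mathcal J(k\varphi)\big)=0\qquad\text{for}\quad1\leq i\leq2n-1=\dim\PP.
$$
By Castelnuovo--Mumford regularity and theorem A, the sheaf $E\otimes L^k\otimes\mathcal J(k\varphi)$ is generated by its global sections. As $L$ is ample on the fibres over $U$, the sheaf $\rho_*(L^m\otimes E^{-1})$ is not zero for some $m\geq1$, so it has a section $\theta\neq0$. For $j=k+m$ we obtain $\theta\cdot\mathcal J(k\varphi)\subset\mathfrak b_j$.

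Cover $\rho^{-1}(x)$ by finitely many small charts, with frames for which $\varphi\leq0$. There (C) gives
$$
|\mathfrak b_j|^{-2c/j}\leq C_j\,|\theta|^{-2c/j}\,e^{-2c\varphi}.
$$
With respect to $|J|^2$ times the Lebesgue measure, $e^{-2c\varphi}$ is in $L^{a/c}$, and $|\theta|^{-2c/j}$ is in $L^{a/(a-c)}$ for $j$ large. H\"older's inequality proves (\ref{integrable}).

\smallskip
-- {\em Finite generation.} Let $\tau:\PP'\to\PP$ be a projective modification, which is an isomorphism over $U$, such that $\PP'$ is smooth, $\mathfrak b_j\mathcal O_{\PP'}=\mathcal O(-\Phi)$ for a divisor $\Phi$, and the preimage of $\Sing M$ is a divisor with simple normal crossings. The $\Q$-divisor
$$
B:=\frac cj\Phi-K_{\PP'/\PP}-\tau^*\Gamma
$$
lies over $\Sing M$, and (\ref{integrable}) says that its coefficients are $<1$. Write $B=B^+-B^-$ with $B^\pm$ effective and without common component. The divisor $j\tau^*L-\Phi$ has no base points. By Bertini's theorem there is an effective $\Theta\sim_\Q c\,\tau^*L-\frac cj\Phi$ such that $\Delta:=B^++\Theta$ has simple normal crossings and coefficients $<1$. From (\ref{canonical}) we get
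$$
K_{\PP'}+\Delta\sim_\Q(c-n)\,\tau^*L+B^-,
$$
which is big over $M$. For $k$ divisible enough, the direct image of $\mathcal O(k(K_{\PP'}+\Delta))$ on $M$ contains $\mathcal P_{k(c-n)}$, because $B^-$ is effective. Restriction over $U$ gives the opposite inclusion. So (E) shows that, for some $e\geq1$, the algebra $\bigoplus_k\mathcal P_{ke}$ is generated by finitely many tensors of positive degree. We add generators of $\mathcal P_1$ to them, call $H$ the resulting system, and put $Z:=Z_H$.

\smallskip
-- {\em The space $Z$ is a hull.} The $e$-th power of any tensor is, locally over $M$, a polynomial in $H$ with holomorphic coefficients. So every tensor is locally bounded on $Z$, and therefore holomorphic on $Z$.

Suppose that $Z\setminus T^*U$ has an irreducible component $D$ of codimension $1$. It is $\C^*$-invariant. As $Z$ is Stein, $\mathcal O_Z(D)$ has a global section $h$ with a pole along $D$. The Fourier coefficients of $h$ for the action of the circle are homogeneous holomorphic functions on $T^*U$. So they are tensors, or zero in negative degree, and they have no pole. Then all Fourier coefficients of the polar part of $h$ vanish, which is absurd. This proves condition i) of definition \ref{hull}.

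Now (A) shows that $\Psi$ is locally bounded on $Z$. By homogeneity each set $\{\Psi<C\}$ has finite Liouville measure. So $\sigma^n$ is locally square integrable on a resolution of $Z$, and it extends holomorphically there. By i) this form generates the canonical bundle of the regular part of $Z$. Hence (F) applies and gives condition ii).\fin

For an algebraic variety $X$ we write $\C[X]$ for the ring of regular functions. The following algebraic version will be needed in section 4.

\begin{cor}\label{algebraic}
Let $M$ be a normal affine variety and let $H_1,\dots,H_l\in\C[T^*U]$ be tensors of degrees $k_i\geq1$. Assume that $\Psi:=\max_i|H_i|^{1/k_i}$ has finite volume near each point of $M$. Then $\C[T^*U]$ is finitely generated, and its spectrum is a cotangent hull of $M$.
\end{cor}

\parag{Proof} Construct $\PP$ algebraically and let $j$ be a common multiple of the $k_i$. The $H_i^{j/k_i}$ are sections of $L^j$, so $|J|^2|\mathfrak b_j|^{-2n/j}$ is locally integrable on $\PP$. On $\PP'$ this amounts to finitely many strict inequalities, which remain true when $n$ is replaced by a slightly larger rational number $c$. The third step above then applies over the whole of $M$, and shows that a Veronese subring of $\C[T^*U]$ is finitely generated. The normal domain $\C[T^*U]$ is the integral closure of this subring in a finite field extension, so it is finitely generated too. Its spectrum is $Z_H$ for a system $H$ of homogeneous generators, and the last step above applies.\fin

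\section{Characterization of quotient singularities}

\subsection{Hulls with a fibre of minimal dimension}

\begin{thm}\label{criterion}
Let $Z=Z_H$ be a cotangent hull of $M$. A point $x$ of $M$ is a quotient singularity if and only if $\dim Z_x=n$.
\end{thm}

One implication is lemma \ref{easy}. Until the end of this paragraph we assume that $\dim Z_x=n$, and we shrink $M$ so that all fibres of $Z$ have dimension $n$. For a covector $p$ we put $|p|_H:=\max_i|H_i(p)|^{1/k_i}$.

\begin{lemma}\label{triangle}
There is a constant $C$ such that $|p+p'|_H\leq C\,(|p|_H+|p'|_H)$ for all $m\in U$ near $x$ and all $p,p'\in T^*_mU$.
\end{lemma}

\parag{Proof} Let $Z_2$ be the normalization of the closure of $T^*U\times_UT^*U$ in $Z\times Z$. It has dimension $3n$, and its part over $\Sing M$ has dimension at most $(n-2)+2n$. So the functions $H_i(p+p')$ extend holomorphically to $Z_2$. Over a compact neighbourhood of $x$ they are bounded on the compact set $\{|p|_H+|p'|_H\leq1\}$, and we conclude by homogeneity.\fin

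\parag{Terminology} A {\bf cover} is a finite surjective map of germs $q:(W,w)\to(M,x)$ with $W$ normal. We put $W^\circ:=q^{-1}(U)$. Its complement has codimension at least $2$, so holomorphic functions on $W^\circ$ extend to $W$. A {\bf covector field} on $W$ is a germ at $w$ of a holomorphic map $p:W^\circ\to T^*U$ such that $\pi\circ p=q$. Its {\bf value} is the point $(H\circ p)(w)$ of $\C^l$.

\begin{lemma}\label{frame}
There are a Galois cover $W$ and $n$ covector fields on $W$ which are linearly independent at each point of $W^\circ$.
\end{lemma}

\parag{Proof} Fix an algebraic closure of the field of meromorphic germs at $x$. Its finite subextensions correspond to a directed system of covers, in which the Galois covers are cofinal. Let $\mathcal V$ be the union of the spaces of covector fields on these covers. It is a complex vector space, on which the value is well defined.

Each point of $H(Z_x)$ is a value. Indeed, given $z\in Z_x$, choose $n$ holomorphic germs at $z$ whose common zero set meets $Z_x$ only at $z$. An irreducible component of this zero set has dimension at least $n$ and is finite over $(M,x)$. So its normalization is a cover, and its map to $Z$ is a covector field with value $H(z)$.

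By lemma \ref{triangle} the fields with value $0$ form a subspace $\mathcal V_0$. For $p\in\mathcal V$ and $p'\in\mathcal V_0$, the value of $p+tp'$ is a polynomial in $t\in\C$. The same lemma shows that it is bounded, so it is constant. Hence the value map factors through $\mathcal V/\mathcal V_0$. It is polynomial on each finite dimensional subspace, and its image contains the $n$-dimensional set $H(Z_x)$. It follows that $\dim\mathcal V/\mathcal V_0\geq n$.

Choose $p_1,\dots,p_n$ independent modulo $\mathcal V_0$, and a Galois cover $W$ on which they are defined. The map $H(\sum c_ip_i)$ is holomorphic on $W\times\C^n$ and has no zero on $\{w\}\times\{|c|=1\}$. After shrinking $W$ it has no zero on $W\times\{|c|=1\}$, which is the assertion.\fin

\parag{Proof of theorem \ref{criterion}} Let $W$ be given by lemma \ref{frame} and let $G$ be its Galois group. The covector fields on $W$ form a free $\mathcal O_{W,w}$-module $\mathcal F$ with basis $p_1,\dots,p_n$, on which $G$ acts by composition. Choose a $G$-stable vector space $V$ complementary to $\mathfrak m_w\mathcal F$. By Nakayama's lemma a basis $\alpha_1,\dots,\alpha_n$ of $V$ is a basis of $\mathcal F$. So, for $w'\in W^\circ$ near $w$, the evaluation $V\to T^*_{q(w')}U$ is bijective.

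An element of $G$ which fixes $w'$ does not change this evaluation, so it belongs to the kernel $G_0$ of $G\to GL(V)$. Put $M_1:=W/G_0$. The group $G/G_0$ acts freely on the preimage $U_1$ of $U$ in $M_1$. Thus $U_1\to U$ is unramified, and the $\alpha_i$ descend to a frame of holomorphic $1$-forms on the manifold $U_1$. As $M=M_1/(G/G_0)$, it remains to see that $M_1$ is smooth. For this we use the extension of forms to a resolution, as van Straten and Steenbrink did for the Lipman--Zariski problem [S-S.85].

The dual frame $\xi_1,\dots,\xi_n$ consists of holomorphic vector fields on $M_1$, since $M_1$ is normal. Let $\gamma:\D\to M_1$ be a holomorphic arc such that $\gamma(0)$ is the base point and $\gamma(s)\in U_1$ for $s\neq0$. View $\alpha_i$ as a map $U_1\to T^*U$, so that $\alpha_i^*\lambda=\alpha_i$. Since $H\circ\alpha_i$ is holomorphic on $M_1$, the punctured arc $\alpha_i\circ\gamma$ extends to an arc in $Z$. This arc lifts to a resolution of $Z$, on which $\lambda$ is holomorphic. Therefore $\gamma^*\alpha_i=a_i(s)\,ds$ with $a_i$ holomorphic on $\D$.

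Consequently $s\mapsto(s,\gamma(s))$ is an integral curve of the holomorphic vector field $\partial_s+\sum a_i(s)\xi_i$ on $\D\times M_1$. The flow of a holomorphic vector field on a complex space consists of local isomorphisms [Kp.65]. As $\gamma(s)$ is a smooth point for $s\neq0$, so is $\gamma(0)$.\fin

\subsection{Proof of the main theorem}\label{proofmain}

\parag{Proof of theorem \ref{main}} We have to show that iii) implies i), and we may assume that $x$ is singular. By theorem \ref{existence} we may also assume that $M$ has a cotangent hull $Z$. Suppose that $x$ is not a quotient singularity. By theorem \ref{criterion} the fibre $Z_x$ has an irreducible component $F$ of dimension $>n$. Blowing up $F$ and resolving, we get a resolution $\tilde Z\to Z$, which is an isomorphism over $T^*U$, and a prime divisor $D$ which maps onto $F$. By lemma \ref{isotropic} the pull-back of $\lambda$ to $D$ is not zero.

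Hence, through a general point of $D$, there is a holomorphic map $p:\D^2\to\tilde Z$ with relatively compact image such that
$$
p(u,0)\in D,\qquad p(u,s)\in T^*U\ \text{ for }s\neq0,\qquad|\lambda(\partial p/\partial u)|\geq b>0.
$$
By (A) the function $\Psi$ is locally bounded on $Z$, so $\Psi(p(u,s))\leq C$ for $s\neq0$. Put $g_s(u):=\pi(p(u,s))$. For $s\neq0$ these are holomorphic discs in $U$, and they converge uniformly to $x$ when $s\to0$. By the definition of the Liouville form, the covector $p(u,s)$ takes the value $\lambda(\partial p/\partial u)$ on the vector $g_s'(u)$. So $\|g_s'(u)\|\geq b/C$ for all $u$, and $\beta(x)\geq b/C$. This contradicts iii).\fin

\parag{Example} Let us see how Mori's theorem appears as the case of a cone. Let $X$ be a projective manifold with $T_X$ ample. It is a Fano manifold, so it is simply connected. Choose an ample line bundle $L$ with primitive first Chern class, and let $M:=\Spec\bigoplus_{k}H^0(X,L^k)$. The complement of the vertex is $L^{-1}$ minus its zero section, which is simply connected. Suppose that the vertex is singular, so that this complement is $U$.

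The manifold $\PP(T^*U)/\C^*$ is the projective bundle over $X$ attached to the Atiyah extension of $L$. The Euler vector field is a section of its tautological bundle $\mathcal O(1)$, with divisor $\PP(T^*X)$, on which $\mathcal O(1)$ is ample. This divisor meets every compact curve: a curve which avoids it is finite over $X$ and provides the pull-back of $L$ with a holomorphic connection. By the Nakai--Moishezon criterion $\mathcal O(1)$ is ample.

So $\mathcal O(k)\otimes L^{-1}$ is generated by sections $H_i$ for some $k$. These are tensors of degree $k$ on $M$, of weight $-1$ for the homotheties of the cone. Put $\Psi:=\max|H_i|^{1/k}$ and $\phi:=|\cdot|^{2/k}$, where $|\cdot|$ is a negatively curved norm on $L^{-1}$. The function $\Psi$ and the dual norm of $\mathcal L_\phi$ have the same weight, so their ratio is bounded above and below. Lemma \ref{dominated}, applied to a multiple of $\phi$, and theorem \ref{main} show that the vertex is a quotient singularity. Its local fundamental group is trivial, so it is smooth after all. Thus $M\simeq\C^n$ with a linear action of $\C^*$, free outside the origin, and $X\simeq\PP^{n-1}$.\footnote{We do not offer this as an independent proof, since (E) belongs to the theory which grew out of [Mo.79].}\hfill$\square$

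\section{Direct factors of smooth varieties}

In this section $f:Y\to M$ is a morphism of irreducible complex affine varieties, with $Y$ smooth of dimension $n+r$. We assume that $f$ is {\bf split}, which means that $\C[M]\to\C[Y]$ has a $\C[M]$-linear retraction. Finite surjections onto normal varieties, quotients by reductive groups and their compositions are split. The variety $M$ is then normal, and its singularities are rational [Bo.87] and even of klt type [Z.24].

\subsection{Statement and preliminaries}

\begin{thm}\label{split}
In this situation the points of $M$ which are not quotient singularities form a Zariski closed subset. Let $\Sigma$ be an irreducible component of it, of codimension $c$, and let $d$ be the dimension of the fibre of $f$ over a general point of $\Sigma$. Then
$$
d\geq r+1\qquad\text{and}\qquad 2d\geq r+c.
$$
In particular, an isolated singular point whose fibre has dimension less than $\frac12\dim Y$ is a quotient singularity.
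\end{thm}

The first inequality also follows from [L.26], corollary 1.9. The new one is the second.

\parag{Notation} The retraction extends to $\C[f^{-1}(U)]\to\C[U]=\C[M]$. So $f$ remains split if we remove from $Y$ the divisors contained in $f^{-1}(\Sing M)$. This keeps $Y$ affine and can only decrease $d$. We therefore assume that
\begin{equation}\label{nodivisor}
\dim f^{-1}(\Sing M)\leq n+r-2.
\end{equation}
Put $V:=f^{-1}(U)\times_UT^*U$. This is a smooth irreducible variety of dimension $2n+r$. Put also $P:=\C[T^*U]$ and $Q:=\C[V]$, and let $K$ be the function field of $T^*U$. By base change the retraction gives a $P$-linear retraction $Q\to P$.

Let $\kappa:V\to T^*Y$ be the map $(y,p)\mapsto p\circ d_yf$. If $\lambda_Y$ is the Liouville form of $T^*Y$, then
\begin{equation}\label{liouville}
\kappa^*\lambda_Y=\lambda\quad\text{on }V.
\end{equation}
For a finitely generated subalgebra $A$ of $P$, let $W_A$ be the spectrum of the subalgebra of $Q$ generated by $A$ and $\kappa^*\C[T^*Y]$. It maps to $\Spec A$ and to $T^*Y$.

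\begin{lemma}\label{splithull}
There are tensors $H_i\in P$ such that $\max|H_i|^{1/k_i}$ has finite volume near each point of $M$. Hence $P$ is finitely generated and $\Spec P$ is a cotangent hull of $M$.
\end{lemma}

\parag{Proof} Let $A_0\subset P$ be generated by the tensors of degree $0$ and $1$, so that $T^*U$ is open in $\Spec A_0$. By the flattening theorem ([R-G.71], 5.2.2) there is a proper birational morphism $Z'\to\Spec A_0$, with $Z'$ smooth, such that the strict transform $W'$ of $W_{A_0}$ is flat over $Z'$. Its image $\Omega\subset Z'$ is open. Each prime divisor of $\Omega$ is dominated by a prime divisor of the normalization of $W'$, along which the pull-back of $\lambda$ is regular by (\ref{liouville}). In characteristic zero such a pull-back cannot remove a pole. So $\lambda$ is regular on $\Omega$.

Let $\mathcal O$ be a valuation ring of $K$ which contains $P$. The $K$-linear extension of the retraction maps the subring $\mathcal O\cdot Q$ of $\C(V)$ to $\mathcal O$. So the maximal ideal of $\mathcal O$ does not generate the unit ideal of $\mathcal O\cdot Q$, and some valuation ring of $\C(V)$ contains $Q$ and dominates $\mathcal O$. This ring has a centre on $W_{A_0}$, hence on $W'$. Therefore the centre of $\mathcal O$ on $Z'$ is in $\Omega$.

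The valuation rings of $K$ which contain $A_0$ form a compact subset of $\{0,1\}^K$. In it, the conditions ``to contain a given tensor'' and ``to have centre in $\Omega$'' are open and closed. So there is an algebra $A\supset A_0$, generated over $\C[M]$ by finitely many tensors $H_i$ of positive degree, such that every valuation ring containing $A$ has its centre in $\Omega$. A resolution of $\Spec A$ which maps to $Z'$ then maps into $\Omega$, so $\lambda$ and $\sigma^n$ are regular on it. The set $\{\max|H_i|\leq1\}$ in this resolution is proper over $M$, whence the first assertion. The second is corollary \ref{algebraic}.\fin

From now on $Z:=\Spec P$ and $W:=W_P$. The group $\C^*$ acts on both, compatibly with $W\to Z$, and $W\to Y$ is invariant. For $x\in M$ let $o_x$ be the unique fixed point in $Z_x$. For $y\in Y$ let $I_y\subset Z_{f(y)}$ be the image of the fibre $W_y$. It is a constructible set.

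\begin{lemma}\label{Iy}
We have $\dim I_y\leq n$ for all $y\in Y$.
\end{lemma}

\parag{Proof} Take a divisorial valuation of $\C(W)$ whose centre is an irreducible component of $W_y$. Its restriction to $K$ is centred on the closure $F$ of the image of this component. This restriction is not trivial, so it is divisorial. Hence there are resolutions $\tilde W$ and $\tilde Z$, a morphism $\tilde W\to\tilde Z$, and prime divisors $D'\subset\tilde W$ and $D\subset\tilde Z$ such that $D'$ lies over $y$ and dominates $D$, and $D$ maps onto $F$. The morphism $\tilde W\to T^*Y$ sends $D'$ into $T^*_yY$, on which $\lambda_Y$ vanishes. By (\ref{liouville}) the pull-back of $\lambda$ to $D'$ is zero, and so is its pull-back to $D$. Lemma \ref{isotropic} gives $\dim F\leq n$.\fin

The last lemma uses the classical localization of purity by means of an injective hull (see [H-R.74]).

\begin{lemma}\label{lifting}
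For each $x\in M$ there is a point $w_0\in W$ over $o_x$ such that every morphism from a smooth pointed curve to $(Z,o_x)$ lifts locally, after a ramified change of parameter, to a holomorphic arc in $W$ with origin $w_0$.
\end{lemma}

\parag{Proof} Let $E$ be the injective hull of the residue field of $P$ at $o_x$ and let $\eta$ generate its socle. As $P$ is a direct factor of $\C[W]$, the element $\eta\otimes1$ of $E\otimes_P\C[W]$ is not zero. Choose a closed point $w_0$ in its support. It lies over $o_x$. The map $E\to E\otimes_P\mathcal O_{W,w_0}$ is injective, because it is so on the socle. A module $N$ of finite length supported at $o_x$ embeds in a power of $E$, so $N\to N\otimes_P\mathcal O_{W,w_0}$ is injective too.

Let $(C,a)\to(Z,o_x)$ be a pointed curve with local parameter $s$. Taking $N=\mathcal O_{C,a}/(s^k)$ for all $k$, we see that $s$ is not nilpotent in the local ring of $C\times_ZW$ at $(a,w_0)$. So some curve through this point has $s\not\equiv0$, and its normalization gives the lifting.\fin

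\subsection{The dimension of the fibres}

\parag{Proof of theorem \ref{split}} By theorem \ref{criterion} the non-quotient locus is $\{x:\dim Z_x>n\}$. It is Zariski closed, because $\dim Z_x$ is the dimension of $Z_x$ at $o_x$. Replacing $M$ by an affine open subset, we may assume that this locus is $\Sigma$ and that all fibres of $f$ over $\Sigma$ have dimension $d$. For $x\in\Sigma$ let $y_0\in f^{-1}(x)$ be the image of the point $w_0$ of lemma \ref{lifting}.

\smallskip
-- We first prove that
\begin{equation}\label{bound}
\dim Z_x\leq n+d-1\qquad\text{for all }x\in\Sigma.
\end{equation}
Let $I:=\{(y,z)\in f^{-1}(x)\times Z_x : z\in I_y\}$. This constructible set has dimension at most $n+d$ by lemma \ref{Iy}. For $z\in Z_x$, the curve $t\mapsto t\cdot z$ passes through $o_x$ at $t=0$. So there is an arc $w(t)$ with origin $w_0$ lying over $t^e\cdot z$, for some $e\geq1$. For $t\neq0$ the point $t^{-e}\cdot w(t)$ lies over $z$, and its image in $Y$ tends to $y_0$ when $t\to0$. Hence either $z\in I_{y_0}$, or the fibre of $I$ over $z$ has positive dimension. It follows that $\dim(Z_x\setminus I_{y_0})\leq n+d-1$. Since $\dim I_{y_0}\leq n<\dim Z_x$, we get (\ref{bound}).

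\smallskip
-- Suppose now that $d\leq r$ or that $2d\leq r+c-1$. Let $\bar V$ be the closure of $V$ in $Y\times Z$. We claim that $\bar V\setminus V$, which is the part of $\bar V$ over $\Sing M$, has dimension at most $2n+r-2$. Over $\Sing M\setminus\Sigma$ this follows from (\ref{nodivisor}), because the fibres of $Z$ have dimension $n$ there. The part over $\Sigma$ has dimension at most $d+\dim\pi^{-1}(\Sigma)$. By definition \ref{hull} and by (\ref{bound}),
$$
d+\dim\pi^{-1}(\Sigma)\leq\min\{\,d+2n-2,\ \ 2d+2n-c-1\,\},
$$
and under either assumption this is at most $2n+r-2$.

So $Q$ is the normalization of $\C[\bar V]$. As $\C[\bar V]\subset\C[W]\subset Q$, the morphism $W\to\bar V$ is finite and surjective.

Take $x\in\Sigma$ and $z\in Z_x$. Choose a morphism $\zeta$ from a smooth pointed curve, with local parameter $s$, such that $\zeta(0)=z$ and $\zeta(s)\in T^*U$ for small $s\neq0$. Apply lemma \ref{lifting} to the curve $s\cdot\zeta(s)$. We get an arc $y(t)$ in $Y$, with origin $y_0$, such that $f(y(t))=\pi(\zeta(t^e))$. The points $(y(t),\zeta(t^e))$ of $V$ converge to $(y_0,z)$. So $(y_0,z)\in\bar V$, and the surjectivity of $W\to\bar V$ gives $z\in I_{y_0}$. Thus $Z_x=I_{y_0}$, which contradicts lemma \ref{Iy}.\fin

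\parag{Example} For $a\geq2$ let $M$ be the variety of $a\times a$ matrices of rank at most one, and let
$$
f:\C^a\times\C^a\to M,\qquad(u,v)\mapsto(u_iv_j)_{i,j}.
$$
This is the quotient by $\C^*$ acting with weights $1$ and $-1$, so $f$ is split. The origin is the only singular point. It is not $\Q$-factorial, so it is not a quotient singularity. Here $r=1$, $c=2a-1$ and $d=a$, so that $2d=r+c$. For $a=2$ we also have $d=r+1$. Hence both inequalities of theorem \ref{split} are sharp.

By lemma \ref{splithull} a punctured neighbourhood of the origin carries a semipositive metric of finite volume. So the condition $\beta(x)=0$ cannot be omitted from theorem \ref{main}. We do not know whether it can be omitted for Hermitian metrics.\hfill$\square$

\parag{References}
\begin{itemize}
\item{[B-M]} Barlet, D. and Magn\'usson, J. {\it On the nearly smooth complex spaces}, arXiv:1710.08105.
\item{[Be.00]} Beauville, A. {\it Symplectic singularities}, Invent. Math. 139 (2000), pp. 541-549.
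\item{[BCHM]} Birkar, C., Cascini, P., Hacon, C. and McKernan, J. {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), pp. 405-468.
\item{[Bo.87]} Boutot, J.-F. {\it Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987), pp. 65-68.
\item{[DHP]} Das, O., Hacon, C. and P\u aun, M. {\it On the 4-dimensional minimal model program for K\"ahler varieties}, Adv. Math. 443 (2024).
\item{[D.92]} Demailly, J.-P. {\it Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), pp. 361-409.
\item{[D.12]} Demailly, J.-P. {\it Analytic methods in algebraic geometry}, International Press (2012).
\item{[F-L.25]} Fu, B. and Liu, J. {\it The affine closure of cotangent bundles of horospherical spaces}, preprint (2025).
\item{[Fj.22]} Fujino, O. {\it Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.
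\item{[G-R.56]} Grauert, H. and Remmert, R. {\it Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956), pp. 175-194.
\item{[G-Z.15]} Guan, Q. and Zhou, X. {\it A proof of Demailly's strong openness conjecture}, Ann. of Math. 182 (2015), pp. 605-616.
\item{[G.03]} Gurjar, R. V. {\it On a generalization of Mumford's result and related question}, in Advances in Algebra and Geometry, Hindustan Book Agency (2003), pp. 171-178.
\item{[H-R.74]} Hochster, M. and Roberts, J. {\it Rings of invariants of reductive groups acting on regular rings are Cohen-Macaulay}, Adv. Math. 13 (1974), pp. 115-175.
\item{[Kl.06]} Kaledin, D. {\it Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006), pp. 135-156.
\item{[Kp.65]} Kaup, W. {\it Infinitesimale Transformationsgruppen komplexer R\"aume}, Math. Ann. 160 (1965), pp. 72-92.
\item{[K-S.21]} Kebekus, S. and Schnell, C. {\it Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021), pp. 315-368.
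\item{[Kb.75]} Kobayashi, S. {\it Negative vector bundles and complex Finsler structures}, Nagoya Math. J. 57 (1975), pp. 153-166.
\item{[K.07]} Koll\'ar, J. {\it Lectures on Resolution of Singularities}, Princeton University Press (2007), \S2.24.
\item{[L-T.21]} Lee, M.-C. and Tam, L.-F. {\it K\"ahler manifolds with almost nonnegative curvature}, Geom. Topol. 25 (2021).
\item{[GL.18]} Liu, G. {\it Gromov-Hausdorff limits of K\"ahler manifolds with bisectional curvature lower bound}, Comm. Pure Appl. Math. 71 (2018).
\item{[L.26]} Liu, Z. {\it Local structure of finite morphisms from smooth varieties}, arXiv:2612.27890.
\item{[Ma.00]} Matsushita, D. {\it Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000), pp. 389-391.
\item{[Mo.79]} Mori, S. {\it Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), pp. 593-606.
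\item{[R-G.71]} Raynaud, M. and Gruson, L. {\it Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971), pp. 1-89.
\item{[S-Y.80]} Siu, Y.-T. and Yau, S.-T. {\it Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980), pp. 189-204.
\item{[S-S.85]} van Straten, D. and Steenbrink, J. {\it Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg 55 (1985), pp. 97-110.
\item{[X.26]} Xu, Z. {\it Finite covers and quotient singularities}, arXiv:2612.24504.
\item{[Z.24]} Zhuang, Z. {\it Direct summands of klt singularities}, Invent. Math. 237 (2024).
\end{itemize}

\end{document}
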